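\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Non-Gaussian fluctuations of the Euclidean travelling salesman tour}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sample a Poisson process in a large cube of $\R^d$, with an intensity that is smooth, periodic and bounded away from zero, and join its points by a shortest closed tour. The length of a random optimal tour is commonly expected to be asymptotically normal, because distant parts of the tour should be almost independent.

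We prove that both expectations fail in every dimension $d\ge3$. For a suitable intensity and an explicit sequence of cubes, the variance of the length is of the order of the volume, but no subsequence has a normal limit. The fluctuations can be made arbitrarily close to the minimum of two independent normal variables, and the shortest tour has long-range order. The same fluctuations occur for samples of fixed size. The case of constant intensity remains open.
\end{abstract}

\section{Introduction and main results}

The shortest tour through random points is a central example in probabilistic combinatorial optimization \cite{Steele,Yukich}. Its length obeys the law of large numbers of Beardwood, Halton and Hammersley \cite{BHH}, and there are upper bounds \cite{RT,Steele} and lower bounds \cite{ChaLower} on its fluctuations. Whether these fluctuations are Gaussian is a long-standing problem. It is widely believed that they are, see \cite[Section 5]{ChaSurvey}.

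Related problems support this belief. Central limit theorems hold for the Euclidean minimal spanning tree \cite{Alexander,KL}, for many proximity graphs \cite{PY} and for monomer-dimer ground states \cite{KR}. They have recently been obtained for the random assignment problem \cite{Mordant} and for quadratic matching in dimensions five and higher \cite{Feng}. The usual route in spatial models is to show that the effect of a local change is determined locally. This route does not rely on the points being uniform. For instance, the central limit theorem of \cite{Penrose} concerns functions of i.i.d.\ variables indexed by $\Z^d$, and a Poisson process with periodic intensity is such a family.

In this paper, we ask whether the tour length is asymptotically normal for every smooth, positive and periodic intensity, and we show that for $d\ge3$ the answer is no. In our example the shortest tour has two macroscopically different ways of being nearly optimal, and it takes the cheaper one. To our knowledge, this is the first example of non-Gaussian fluctuations for tours through independent points with a density bounded above and below. The closest earlier counterexample is that of Arlotto and Steele \cite{AS}, in which the law of large numbers fails for a dependent sequence of points. We do not decide the conjecture for uniform points in a cube.

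\paragraph{Organization of the paper.}
The remainder of this section defines the intensity and states the theorems. Section~\ref{sec:disc} treats other sampling schemes and discusses the mechanism behind the results. Section~\ref{sec:proofs} contains the proofs.

\subsection{Tours and the limiting law}

A \emph{tour} of a finite set in $\R^d$ is a closed polygon with that vertex set. By the triangle inequality, any closed walk through the set is at least as long as a shortest tour, even if it repeats points or visits other points.

We write $d_W(X,Y)$ for the Wasserstein distance between the laws of $X$ and $Y$, i.e., the infimum of $\E|X-Y|$ over all couplings. For independent standard normal variables $Z_1,Z_2$, let
\[
Y_\star:=\min(Z_1,Z_2)+1/\sqrt\pi,\qquad \delta_\star:=\inf_{\sigma\ge0}d_W(Y_\star,\sigma Z_1).
\]
The variable $Y_\star$ is centred. Its third moment is negative, since $\min(Z_1,Z_2)$ has the law of $(Z_1-|Z_2|)/\sqrt2$. Hence $Y_\star$ is not normal, and $\delta_\star>0$.

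\subsection{Model description}\label{ssec:model}

Fix $d\ge3$ and put $k:=2d-1$. The intensity will be concentrated near the vertices of a periodic graph $G$. Divide $\R^d$ into \emph{cells} $Q_v:=Kv+[0,K)^d$, $v\in\Z^d$, where $K$ is a large constant. The \emph{mirror} of a cell is the hyperplane through its centre orthogonal to $e_1$.

The graph $G$ consists of regular polygons with unit sides, joined by \emph{wires}. A wire is a path of at least two unit edges whose interior vertices have degree two. Since $G$ will be invariant under $K\Z^d$ and under reflection in the mirrors, we describe only the right half of one cell.

\begin{itemize}
\item The \emph{dial} is a polygon with $8k+2$ vertices at the centre of the cell. The mirror bisects two of its sides. Its vertices in the right half are $p_0,p_1,\dots,p_{4k}$, in this order. It has two perfect matchings, both mirror symmetric. \emph{State $0$} is the one containing $p_1p_2,p_3p_4,\dots$, and \emph{state $1$} is the one containing $p_0p_1,p_2p_3,\dots$.

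\item The \emph{hub} is a row of $k$ squares, in which consecutive squares are joined by one wire. No corner receives more than one wire, so $2k+2$ corners remain free.

\item There is one \emph{gate} on each of the $k$ faces of the cell that meet its right half. A gate consists of two octagons, centred on the face and perpendicular to it, and is shared with the adjacent cell. Each octagon has two sides parallel to the face, called \emph{chords}, one in each cell. The ends of the chords are the \emph{entries} of the gate. They are numbered $1,3$ on the first octagon and $2,4$ on the second, and reflection in the face preserves the numbers.

\item For $1\le j\le k$, wires join $p_{4j-3},p_{4j-2},p_{4j-1}$ to entries $1,2,3$ of the $j$th gate. The free corners of the hub are wired to the $k$ entries numbered $4$, to the $k+1$ vertices $p_0,p_4,\dots,p_{4k}$, and, across the mirror, to the hub of the left half.
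\end{itemize}

\begin{lemma}[Unit-distance drawing]\label{lem:draw}
There are $K\ge2$ and $\gamma\in(0,1]$ such that $G$ can be drawn with the above symmetries, with adjacent vertices at distance $1$ and all other pairs at distance at least $1+\gamma$. Within distance $10$ of a polygon, $G$ consists of that polygon and straight radial wires. The only vertices within distance $1.2$ of a face are the octagon vertices that are not entries, and these are at distance $1/2$.
\end{lemma}

Let $0<\varepsilon\le\gamma/20$. Each cell has two \emph{slots}, namely the point $z:=p_1+\varepsilon(p_0-p_1)$ and its mirror image. Let $\lambda$ be large enough that $r:=\lambda^{-2}\le\varepsilon$, and let $\varphi_r$ be a smooth radial probability density supported in the ball of radius $r$ about the origin. Our intensity is
\begin{equation}\label{eq:rho}
\rho(y):=\lambda\sum_{x\text{ vertex of }G}\varphi_r(y-x)+\log2\sum_{z\text{ slot}}\varphi_r(y-z)+\lambda^{-1}.
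\end{equation}
It is smooth, strictly positive and $K\Z^d$-periodic. For \emph{even} $L\ge6$, let
\[
W_L:=[1,KL-1]^d,\qquad \Lambda:=\{0,\dots,L-1\}^d.
\]
Let $T_L$ be the length of a shortest tour through the points in $W_L$ of a Poisson process with intensity $\rho$. If there are several shortest tours, we pick one uniformly. The intensity does not depend on $L$, and all limits in $L$ are along even integers.

\subsection{Statement of main results}

Our first result is that the central limit theorem fails:

\begin{theorem}[Failure of the central limit theorem]\label{thm:noclt}
Let $d\ge3$. If $\varepsilon$ is small enough, and $\lambda$ is large enough depending on $\varepsilon$, then
\[
0<\liminf_{L\to\infty}L^{-d}\Var T_L\le\limsup_{L\to\infty}L^{-d}\Var T_L<\infty .
\]
Moreover, for any $a_L\in\R$ and $c_L>0$, no subsequence of $(T_L-a_L)/c_L$ converges in distribution to a standard normal variable.
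\end{theorem}

This follows from a description of the fluctuations:

\begin{theorem}[Minimum of two normal variables]\label{thm:min}
Let $d\ge3$ and $\delta>0$. If $\varepsilon$ is small enough, and $\lambda$ is large enough depending on $\varepsilon$, then, for a constant $\alpha\in[\varepsilon,2\varepsilon]$,
\[
\limsup_{L\to\infty}d_W\Big(\frac{2(T_L-\E T_L)}{\alpha L^{d/2}},\,Y_\star\Big)\le\delta .
\]
\end{theorem}

The two normal variables correspond to two phases, which are visible in the tour. Let $J_v$ be the indicator that the shortest tour passes within distance $1/4$ of the midpoint of the side $p_2p_3$ in $Q_v$. Write $|v|:=v_1+\dots+v_d$.

\begin{theorem}[Long-range order]\label{thm:lro}
Let $d\ge3$ and $\delta>0$. If $\varepsilon$ is small enough, and $\lambda$ is large enough depending on $\varepsilon$, then, for all even $L\ge6$ and all $u,v\in\Lambda$,
\[
(-1)^{|u|+|v|}\operatorname{Cov}(J_u,J_v)\ge\tfrac14-\delta .
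\]
\end{theorem}

The gates force the dials of adjacent cells into opposite states, as long as the tour follows $G$. Two things make it difficult to show that this order survives. First, the Poisson process has a positive density of missing and stray points, near which we have no control on the tour, and the requirement of forming a single cycle links these places over long distances. Second, the random gain from changing the phase in a region must be compared with the cost of its boundary, simultaneously for all regions.

\section{Consequences and discussion}\label{sec:disc}

\subsection{Other sampling schemes}

The randomness of the number of points plays no role:

\begin{corollary}[Samples of fixed size]\label{cor:iid}
Theorem~\ref{thm:min} and the second assertion of Theorem~\ref{thm:noclt} also hold for the shortest tour through $\lfloor\int_{W_L}\rho\rfloor$ i.i.d.\ points with density proportional to $\rho$ on $W_L$.
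\end{corollary}

\begin{remark}[Uniform points in a periodic domain]
The proofs use only the symmetries of the three terms in \eqref{eq:rho}, the masses and supports of the first two, and the bound $O(1/\lambda)$ on the mass of the third in a cell. They therefore also apply to a constant intensity on a connected periodic open set. Take balls of radius $r$ about the vertices and smaller balls about the slots, and join them by very thin tubes.
\end{remark}

\subsection{Relation to the random field Ising model}

After reversing the states on odd cells, the dials act as ferromagnetic spins and the slots as a weak random field. The random field Ising model is ordered at weak disorder for $d\ge3$, by work of Imbrie \cite{Imbrie} and of Bricmont and Kupiainen \cite{BK}. That an optimal value at phase coexistence should resemble the smaller of two normal variables is a familiar heuristic.

These theorems do not apply to the tour directly, and we adapt their methods instead. We use the idea of Ding and Zhuang \cite{DZ} to transform the disorder together with the configuration inside a contour, and the coarse-graining of Chalker \cite{Chalker} and of Fisher, Fr\"ohlich and Spencer \cite{FFS}. Our transformation is a lattice shift, as in Dobrushin's argument for antiferromagnets \cite{Dob}; see \cite{CZLZ} for extensions of \cite{DZ} to other lattice systems. Encoding logical constraints in a point set is the method of the NP-hardness proofs \cite{Pap,IPS}, and our gate plays the part of the exclusive-or gadget of \cite{GJT}.

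\subsection{What remains open}

Any proof of a central limit theorem for uniform points in dimension $d\ge3$ must use some property that our process lacks. In particular, spatial independence, bounds on the intensity and the order of the variance are not sufficient. Our construction says nothing about $d=2$, where a random field destroys long-range order \cite{AW}.

Theorem~\ref{thm:min} locates all subsequential limits, but it does not show that they coincide. We expect that they do:

\begin{conjecture}[Exact limit]
For small $\varepsilon$ and large $\lambda$, $L^{-d/2}(T_L-\E T_L)$ converges in distribution to the centred minimum of two jointly normal variables.
\end{conjecture}

\section{Proofs}\label{sec:proofs}

Section~\ref{ssec:strategy} fixes the notation and states the main tools. Section~\ref{ssec:geom} proves the geometric lemmas, and Sections~\ref{ssec:contour} and \ref{ssec:shift} prove the two halves of a Peierls argument. Theorem~\ref{thm:lro} is proved in Section~\ref{ssec:lro}, and the results on fluctuations in Sections~\ref{ssec:min} and \ref{ssec:noclt}.

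\subsection{Notation and proof strategy}\label{ssec:strategy}

Constants $c,C>0$ depend only on $d$ and may change from line to line. Put $n:=L^d$, and let $G_L$ be the subgraph of $G$ induced by $W_L$. By Lemma~\ref{lem:draw}, an octagon on an outer face is reduced in $G_L$ to one chord, and nothing else is removed from the cells of $\Lambda$. We identify cells with their indices. Adjacency and connectedness of cells refer to the nearest-neighbour graph, while ``within distance $j$'' refers to the supremum norm on $\Z^d$.

We use the standard isoperimetric inequality in a box $R\subset\Z^d$ with sides at most $m$: for every set $A$,
\begin{equation}\label{eq:iso}
\min(|R\cap A|,|R\setminus A|)\le Cm\cdot\#\{\text{edges between }R\cap A\text{ and }R\setminus A\}.
\end{equation}

\paragraph{The points.}
Sample the three terms of \eqref{eq:rho} separately, and call the resulting points \emph{vertex points}, \emph{slot points} and \emph{stray points}. A slot is \emph{active} if it receives a point, which has probability $1/2$. We describe the cell $v$ by $\omega_v=(h_v,\zeta_v)$. Here $h_v\in\{0,1\}^2$ records which slots are active. The variable $\zeta_v$ records the vertex points, the stray points, and for each slot a sample conditioned to be non-empty, which is used only if the slot is active. Positions are taken relative to $Kv$. Then $(\omega_v)_{v\in\Z^d}$ is i.i.d., $h$ and $\zeta$ are independent, and $T_L=T(\omega)$.

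A cell is \emph{good} if it has no stray point and each of its vertices has a vertex point. Otherwise it is \emph{bad}. Let
\[
b_v:=\ind{v\text{ bad}}+\#\{\text{stray points in }\zeta_v\}+r\,\#\{\text{other points in }\zeta_v\},
\]
so that $b_v\ge r$. Let $\varrho_v$ be the $\ell^1$-distance from $v$ to the nearest good cell of $\Lambda$, or $dL$ if there is none. With $p:=\pr(v\text{ bad})\le C/\lambda$, we have $\pr(\varrho_v\ge j)\le p^j$. Since also $r\lambda\to0$, we get, for each fixed $\theta$ and as $\lambda\to\infty$,
\begin{equation}\label{eq:small}
\E e^{\theta b_v}\to1,\qquad\sup_{L,v}\E(b_v+\varrho_v)^2\to0 .
\end{equation}

\paragraph{The tour.}
The \emph{cluster} of a vertex $x$ consists of its vertex points, together with the points of the nearby slot if $x$ is $p_1$ or its mirror image. It lies within $2\varepsilon$ of $x$. An edge of the shortest tour is \emph{internal} if both ends lie in one cluster, \emph{regular} if it joins the clusters of adjacent vertices, and \emph{irregular} otherwise.

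A cell of $\Lambda$ is \emph{faulty} if it is bad, or meets an irregular edge, or contains a cluster that is left by more than two edges. It is \emph{ideal} if no cell within distance $1$ of it is faulty.

A \emph{standard pattern} is a subgraph of $G_L$ that consists of all wires, a perfect matching of each dial and of each square, the six sides other than chords of each octagon inside $W_L$, and the one chord of each octagon on an outer face. Every vertex has degree two in such a pattern.

\begin{lemma}[Ideal cells]\label{lem:ideal}
In an ideal cell, each cluster is visited in one stretch, and the edges between clusters follow a standard pattern. The dials of adjacent ideal cells are in opposite states.
\end{lemma}

The \emph{phase} of an ideal cell $v$ whose dial is in state $t$ is $\sigma_v:=(-1)^{t+|v|}$. Thus adjacent ideal cells have the same phase.

\paragraph{Removing a contour.}
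Let $\omega'$ be an independent copy of $\omega$, with corresponding variables $b'_v$. For $A\subset\Lambda$, define
\[
\omega^A_v:=\begin{cases}\omega_v&\text{if }v\notin A,\\ \omega_{v+e_1}&\text{if }v\in A,\ v+e_1\in A,\\ \omega'_v&\text{if }v\in A,\ v+e_1\notin A.\end{cases}
\]
No variable is used twice, so $\omega^A$ has the law of $\omega$. A pair $(D,A)$ of subsets of $\Lambda$ is \emph{admissible for $o$} if $D$ is connected and contains $o$, and every edge between $A$ and $\Z^d\setminus A$ has an end in $D$. The following statement is deterministic:

\begin{proposition}[Contour removal]\label{prop:contour}
There is a set of ideal cells, all of the same phase, such that every $o\in\Lambda$ outside this set has an admissible pair $(D,A)$ with
\begin{equation}\label{eq:contour}
T(\omega^A)\le T(\omega)-c_0|D|+C\sum_{v\in D}(\varepsilon+b_v+b_{v+e_1}+b'_v).
\end{equation}
Here $c_0>0$ depends only on $d$.
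\end{proposition}

\paragraph{Shifting the points.}
On the other hand, no such shift is likely to shorten the tour by much:

\begin{proposition}[Uniform bound on shifts]\label{prop:shift}
Let $\beta,\eta>0$. If $\varepsilon$ is small enough and $\lambda$ is large enough, then for all $L$ and $o\in\Lambda$ the following holds with probability at least $1-\eta$: every pair $(D,A)$ admissible for $o$ satisfies $T(\omega^A)\ge T(\omega)-\beta|D|$.
\end{proposition}

\paragraph{Proof strategy of Theorems~\ref{thm:noclt}--\ref{thm:lro}.}
Let $s\in\{+,-\}$ be the more frequent phase among ideal cells, with a tie broken by a fair coin. Call $v$ \emph{typical} if it is ideal and $\sigma_v=s$. The two propositions show that each cell is typical with probability close to one, which gives Theorem~\ref{thm:lro}.

Let $S_\pm$ be the number of active slots in cells $v\in\Lambda$ with $(-1)^{|v|}=\pm1$. These are independent $\mathrm{Bin}(n,1/2)$ variables. An active slot costs $\alpha$ in state $0$ and nothing in state $1$, so the slots cost about $\alpha S_s$ in total. We show that $T-\alpha\min(S_+,S_-)$ has small fluctuations, which gives the other two theorems.

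Reflection in the hyperplane $y_1=KL/2$ preserves $W_L$, the law of the points and the states of the dials. It reverses the parity of cells, because $L$ is even. Therefore
\begin{equation}\label{eq:sym}
(T,s,S_+,S_-)\overset{d}{=}(T,-s,S_-,S_+).
\end{equation}

\subsection{Proofs of geometric results: Lemmas~\ref{lem:draw} and \ref{lem:ideal}}\label{ssec:geom}

\begin{proof}[Proof of Lemma~\ref{lem:draw}]
First draw the right half of a cell of side one, with each polygon shrunk to its centre and each wire drawn as a smooth simple arc. Place the gates in the relative interiors of the faces, with matching positions and orientations on opposite faces. Each arc leaves a centre along a straight segment in the direction of its polygon vertex, and has a straight piece in its middle. The arc that ends on the mirror does so along a segment orthogonal to it. Apart from their ends, the arcs are disjoint and lie in the open half-cell. Such arcs exist because curves in general position do not meet when $d\ge3$.

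Extend the picture by reflection and periodicity, dilate it by $K$, and insert the polygons with unit sides. On each arc, place vertices at consecutive distance one, starting from the polygon vertices or the mirror point at its ends. Stop when the gap left in the middle of the straight piece has length in $(3,4]$. Close this gap with two segments of length two, each subdivided at its midpoint. Make the same choices on all symmetric copies.

For large $K$, two vertices at distance at most $2$ lie on the same wire, or on the radial rays of the same polygon. Along a wire the curvature of the arc is $O(1/K)$, and each step in the closed gap advances by more than $3/4$ along the arc. So non-consecutive vertices are at distance more than $1$. Around an $m$-gon with circumradius $R$, vertices on different rays at radii $R_1,R_2\ge R$ have squared distance at least
\[
4R_1R_2\sin^2(\pi/m)=R_1R_2/R^2\ge1,
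\]
and the distance equals $1$ only for a side of the polygon. Periodicity now gives $\gamma$.

The vertices of an octagon are at distances $1/2$ and $1/2+1/\sqrt2>1.2$ from its face, and its wires point away from the face. The remaining assertions follow for large $K$.
\end{proof}

For a gate inside $W_L$, \emph{cable $i$} is the path formed by the wires at its two entries numbered $i$ and the three octagon sides between these entries.

\begin{proof}[Proof of Lemma~\ref{lem:ideal}]
In a cell that is not faulty, each cluster is non-empty and is left by exactly two edges, both regular. If the cell is ideal, these edges lead to different clusters, since otherwise the tour would consist of only two clusters. So both edges at every vertex of degree two are used. This forces the wires and the prescribed octagon sides, and excludes the chords of octagons inside $W_L$. Each vertex of a dial or square then uses exactly one side, which gives a perfect matching.

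Let two adjacent ideal cells both be in state $0$. Then cables $1$ and $2$ of a common gate form a cycle with one side of each dial. If both are in state $1$, then cables $2$ and $3$ do. In either case the tour would close up without visiting the other clusters.
\end{proof}

We also record the effect of changing one cell.

\begin{lemma}[Changing one cell]\label{lem:cell}
If $\hat\omega$ differs from $\omega$ only at $v\in\Lambda$, then
\[
T(\hat\omega)-T(\omega)\le4\varepsilon\ind{\hat h_v\ne h_v}+C(b_v+\hat b_v+\varrho_v).
\]
\end{lemma}

\begin{proof}
We add detours to the shortest tour of $\omega$. If $v$ is good, this tour passes within $r$ of each vertex of $G_L$ in $Q_v$ and of each active slot there. A newly active slot is reached at cost at most $2(\varepsilon+r)$. After this, each new vertex point or slot point costs at most $4r$, and each new stray point at most $C$. If $v$ is bad, then $b_v\ge1$. We first add a closed walk of length at most $C(1+\varrho_v)$ through all vertices and slots of the cell, and continue in the same way.
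\end{proof}

\subsection{Proof of Proposition~\ref{prop:contour}}\label{ssec:contour}

Let $F$ be the set of faulty cells. A \emph{contour} is a connected component of the set of cells of $\Lambda$ within distance $3$ of $F$. We use two consequences of this definition. All cells within distance $2$ of a non-ideal cell lie in one contour, and all cells met by an irregular edge lie in one contour. The \emph{shell} $H$ is the union of the two outermost layers of $\Lambda$.

\paragraph{The inside of a contour.}
Set $\sigma_v:=+1$ on non-ideal cells. For a contour $\Gamma$, let $E_\Gamma$ be the set of edges $uv$ in $\Gamma$ with $\sigma_u\ne\sigma_v$. By Lemma~\ref{lem:ideal}, an edge with $\sigma_u\ne\sigma_v$ has a non-ideal end, so every unit square of $\Lambda$ containing it lies in one contour. Hence $E_\Gamma$ contains an even number of edges of each unit square. Unit squares generate the cycle space of $\Lambda$, so $E_\Gamma$ is the set of edges between some set $A_\Gamma$ and $\Lambda\setminus A_\Gamma$. Of the two choices for $A_\Gamma$, take one that minimizes $|A_\Gamma\cap H|$, and put
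\[
\hat\Gamma:=\Gamma\cup(A_\Gamma\cap H).
\]
We need three properties of this set.

First, $|\hat\Gamma|\le C|F\cap\Gamma|$. Indeed, let $B$ be the smaller side of the cut $E_\Gamma$. By \eqref{eq:iso}, $|B|\le CL|E_\Gamma|$. A coordinate line that meets $B$ either lies in $B$ or contains an edge of $E_\Gamma$, so there are at most $C|E_\Gamma|$ such lines. Each cell of $H$ is one of the first two or last two cells of some coordinate line. Thus $|A_\Gamma\cap H|\le|B\cap H|\le C|\Gamma|$, and $|\Gamma|\le7^d|F\cap\Gamma|$.

Second, $\hat\Gamma$ is connected. Indeed, $A_\Gamma\cap H$ is a proper subset of the connected set $H$, so each of its components contains an end of an edge of $E_\Gamma$.

Third, every $o\in A_\Gamma$ is within distance $|\hat\Gamma|$ of $\hat\Gamma$. Indeed, if the distance is $R\ge1$, then the cube of side $2R-1$ centred at $o$ lies in $A_\Gamma\setminus H$. Every $e_1$-line through this cube meets $\hat\Gamma$, either on leaving $A_\Gamma$ or in the shell. So $|\hat\Gamma|\ge R$.

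\paragraph{The pair $(D,A)$.}
The function $\sigma\prod_\Gamma(-1)^{\mathbf 1_{A_\Gamma}}$ is constant on $\Lambda$. Hence the ideal cells that lie in no $A_\Gamma$ all have the same phase. They form the set in the proposition.

Any other cell $o$ lies in $\Gamma\cup A_\Gamma$ for some $\Gamma$. Join $o$ to $\hat\Gamma$ by a path of length at most $d|\hat\Gamma|$. Let $D$ be the component of $o$ in the union of this path and all the sets $\hat\Gamma'$, where $\Gamma'$ is a contour. Let $A$ be the symmetric difference of the sets $A_{\Gamma'}$ with $\Gamma'\subset D$. Then
\begin{equation}\label{eq:dense}
|D|\le C|F\cap D|.
\end{equation}
Moreover $A\cap H\subset D$, and every edge between $A$ and $\Lambda\setminus A$ has both ends in $D$. So $(D,A)$ is admissible for $o$.

For $u\in\Lambda\setminus D$, let $\phi(u):=u+e_1$ if $u\in A$, and $\phi(u):=u$ otherwise. Then $\omega^A_u=\omega_{\phi(u)}$, and $\phi(u)\in A$ if and only if $u\in A$. A cell outside $A\cup D$ has no neighbour in $A$. It follows that $\phi$ is injective, and that two cells are adjacent if and only if their images are, in which case both are moved by the same vector. If $\phi(u)\ne u$, then neither cell is in the outermost layer, since $u\notin H$.

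Let $D':=\Lambda\setminus\phi(\Lambda\setminus D)$. By these properties, $D$ and $D'$ contain the same number $N$ of vertices of $G_L$. They are also left by the same number $P$ of edges of $G_L$, which we call \emph{ports}. Both $N$ and $P$ are at most $C|D|$.

Let $w$ be a non-ideal cell. The cells within distance $2$ of $w$ are all in $D$ or all outside $D$. In the first case, $w$ and its neighbours lie in $D'$. In the second case, each of these cells $w'$ equals $\phi(w')$ or $\phi(w'-e_1)$, and so lies outside $D'$. We conclude that $F\cap D'=F\cap D$, and that the cells on both sides of the boundary of $D'$ in $\Lambda$ are ideal. In particular, the tour leaves $D'$ exactly once along each port, and in no other way.

\paragraph{The length removed.}
Delete all edges of the shortest tour that have an end in $D'$. With $B_D$ the number of bad cells in $D$, we claim that their total length is at least
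\begin{equation}\label{eq:removed}
(1-4\varepsilon)(N+P/2)+c|F\cap D|-CB_D .
\end{equation}
Call a cell, and its vertices, \emph{safe} if no bad cell of $\Lambda$ is within distance $1$. At most $3^dB_D$ cells of $D'$ are not safe. An edge leaving the cluster of a safe vertex has length at least $1-4\varepsilon$, and at least $1+\gamma-4\varepsilon$ if it is irregular. Let each safe vertex in $D'$ reserve a length $(1-4\varepsilon)/2$ on two edges leaving its cluster. Let the outer end of each port reserve the same length on that port. These reservations fit, and their total is at least $(1-4\varepsilon)(N+P/2)-CB_D$.

A safe faulty cell in $D$ is faulty for one of two reasons. It may meet an irregular edge. Such an edge has length $x\ge1$ and both ends in $D'$. It meets at most $Cx$ cells, and its unreserved length is at least $\gamma x/(1+\gamma)$. Otherwise, the cell has a cluster left by more than two edges. One of these has unreserved length at least $(1-4\varepsilon)/2$, and each edge arises in this way for at most two cells. So the total unreserved length is at least $c(|F\cap D|-3^dB_D)$, which proves \eqref{eq:removed}.

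\paragraph{The new tour.}
What remains of the tour is a family of paths ending at the ports of $D'$. Move the contents of each cell $\phi(u)$ to $u$. The two ends of a remaining edge move by the same vector. This was noted above for adjacent cells, and an irregular edge lies in a contour disjoint from $D$, on which $\mathbf 1_A$ is constant. We obtain paths of the same total length that visit all points of $\omega^A$ in $W_L$ outside $D$, and that end within $r$ of the outer ends of the ports of $D$.

Let $u\notin D$ be adjacent to $D$. Then $\phi(u)$ is ideal, and the pattern moved to $u$ has phase $\sigma_{\phi(u)}(-1)^{\mathbf 1_A(\phi(u))}$. The function $\sigma(-1)^{\mathbf 1_A}$ changes only across edges with a non-ideal end outside $D$, and no such end is within distance $2$ of $D$. Since $D$ is connected, all these cells $u$ receive the same phase.

Fill $D$ with a standard pattern of this phase, or of either phase if $D=\Lambda$. Use the vertices of $G_L$ themselves, and attach the paths along the ports. This adds a length at most $N+P/2+rP$. The result is a family of cycles, each of which meets $D$.

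Every cycle that meets a cell $u\in D$ passes through a hub of $u$. This needs checking only for the wires from the dial to a gate. At a gate inside $W_L$, the two dials are in opposite states. So cables $1,2,3$ lie on one path, which continues in $u$ through some $p_{4j}$, or its mirror image, to a hub. At a gate on an outer face, the chords join wire $1$ to wire $3$ and wire $2$ to wire $4$. The dial joins wire $2$ to wire $1$ or $3$, and wire $4$ ends at a hub.

We now merge the cycles by Kotzig's switching argument \cite{Kotzig}. If the two sides used in a square of $D$ lie on different cycles, replace them by the other two sides. This preserves the length and merges the two cycles. When no such square is left, each hub of $D$ lies on a single cycle. The two hubs of a cell are joined by a wire, and hubs of adjacent cells are joined by cable $4$. Since $D$ is connected, only one cycle remains.

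Finally, visit the points of $\omega^A$ in $D$ by detours. In the cell $v$ this costs at most $4\varepsilon+C(b_v+b_{v+e_1}+b'_v)$. Comparing the added length with \eqref{eq:removed}, and using \eqref{eq:dense} and $B_D\le\sum_{v\in D}b_v$, we obtain \eqref{eq:contour}. \qed

\subsection{Proof of Proposition~\ref{prop:shift}}\label{ssec:shift}

Let $T^\circ(\omega)$ be the length of a shortest tour that also visits the vertex $p_0$ of the cell $o$. Then $T\le T^\circ$, and $T^\circ\le T+2r$ if $o$ is good. The proof of Lemma~\ref{lem:cell} applies to $T^\circ$, with $\varrho_v$ replaced by $\min(\varrho_v,\|v-o\|_1)$. For finite $A\subset\Z^d$, put
\[
X_A:=T^\circ(\omega^{A\cap\Lambda})-T^\circ(\omega).
\]

\begin{lemma}[Increments]\label{lem:incr}
Let $\theta_0,\kappa>0$. If $\varepsilon$ is small enough and $\lambda$ is large enough, then for all $L,o,A,B$ and all $|\theta|\le\theta_0$,
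\[
\E e^{\theta(X_A-X_B)}\le e^{\kappa\theta^2|A\triangle B|}.
\]
\end{lemma}

\begin{proof}
The two shifted configurations have the law of $\omega$, and they agree outside a deterministic set $U\subset\Lambda$ of at most $2|A\triangle B|$ cells. So they give the same conditional expectation of $T^\circ$, given the cells outside $U$. By the Cauchy--Schwarz inequality, it suffices to show that
\begin{equation}\label{eq:mgf}
\E\exp\big(\theta(T^\circ-\E[T^\circ\mid\omega_{U^c}])\big)\le e^{\kappa\theta^2|U|/8}\qquad\text{for }|\theta|\le2\theta_0 .
\end{equation}

As $L$ is even, $\Lambda$ has a Hamiltonian cycle, and hence a Hamiltonian path ending at $o$. List $U$ as $v_1,\dots,v_m$ along this path. Let $\mathcal F_i$ be generated by $\omega_{U^c}$ and $\omega_{v_1},\dots,\omega_{v_i}$, and let $\Delta_i$ be the martingale differences of $T^\circ$.

Let $y_i$ be the number of consecutive bad cells outside $U$ that directly follow $v_i$ on the path. The $y_i$ are $\mathcal F_0$-measurable and independent, and $\pr(y_i\ge j)\le p^j$. The distance along the path from $v_i$ to the next good cell, or to $o$, is at most
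\[
\sum_{j=0}^{m-i}(1+y_{i+j})\ind{v_{i+1},\dots,v_{i+j}\text{ bad}}.
\]
For $p\le1/2$, its conditional expectation given $\mathcal F_i$ is at most $R_i:=\sum_{j\ge0}2^{-j}(1+y_{i+j})$, where indices are now taken modulo $m$.

Put $\xi_i:=\varepsilon+b_{v_i}+\E b_{v_i}$. Resampling $v_i$ and applying Lemma~\ref{lem:cell} in both directions gives
\[
|\Delta_i|\le C\xi_i+CR_i(\ind{v_i\text{ bad}}+p)\le C\min(\xi_iR_i,\ \xi_i+R_i).
\]
Since $e^x\le1+x+x^2e^{|x|}$, there is $C_1=C_1(d,\theta_0)$ such that
\[
\E[e^{\theta\Delta_i}\mid\mathcal F_{i-1}]\le1+\theta^2\mu e^{C_1R_i},\qquad\mu:=\E[\xi_1^2e^{C_1\xi_1}].
\]
This bound is $\mathcal F_0$-measurable. The function $x\mapsto\log(1+\theta^2\mu e^{C_1x})$ is convex, and $R_i$ is the average of the numbers $2(1+y_{i+j})$ with weights $2^{-j-1}$. Hence the left side of \eqref{eq:mgf} is at most
\[
\E\prod_{i=1}^m\big(1+\theta^2\mu e^{C_1R_i}\big)\le\prod_{i=1}^m\big(1+\theta^2\mu\,\E e^{2C_1(1+y_i)}\big)\le\exp\big(2e^{2C_1}\mu\theta^2m\big),
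\]
provided $pe^{2C_1}\le1/2$. By \eqref{eq:small}, $\mu$ is as small as we wish for small $\varepsilon$ and large $\lambda$.
\end{proof}

\paragraph{Coarse-graining.}
Let $(D,A)$ be admissible for $o$, with $|D|=\ell$. Then $A$ has at most $2d\ell$ boundary edges in $\Z^d$. Partition $\Z^d$ into dyadic blocks of side $2^j$, and let $A_j$ be the union of the blocks that are at least half filled by $A$. Thus $A_0=A$. Applying \eqref{eq:iso} in each block gives $|A_j\triangle A|\le C2^j\ell$, so that
\begin{equation}\label{eq:volume}
|A_j\triangle A_{j+1}|\le C2^j\ell .
\end{equation}

A \emph{boundary pair} consists of two adjacent blocks, exactly one of which is in $A_j$. By \eqref{eq:iso}, their union contains at least $c2^{j(d-1)}$ boundary edges of $A$, and hence a cell of $D$. So there are at most $m_j:=C\ell2^{-j(d-1)}$ boundary pairs. They determine $A_j$, and $A_j$ is empty when $m_j<1$.

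We count the possible sets $A_j$ when $m_j\ge1$. Take a walk from $o$ of length at most $2\ell$ that visits all of $D$. In each boundary pair, mark a block that meets $D$, and list the marked blocks in the order of the walk. By repeating entries, we may assume that a non-empty list has length $m=\lfloor m_j\rfloor$. Starting from the block of $o$, the increments of the block coordinates have total $\ell^1$-norm at most $2\ell$. The number of possible sets $A_j$, over all admissible pairs with $|D|=\ell$, is therefore at most
\begin{equation}\label{eq:entropy}
1+(2d)^m2^{dm}\binom{2\ell+dm}{dm}\le e^{C(j+1)m_j}\le e^{C(j+1)4^{-j}\ell}.
\end{equation}
The last step uses $d\ge3$. The same bound, with a larger $C$, holds for the pairs $(A_j,A_{j+1})$.

\paragraph{Conclusion.}
Apply Lemma~\ref{lem:incr} with $\theta=-\theta_02^{-j}(j+1)^{-2}$. If $\kappa\theta_0$ is small compared with $\beta$, then \eqref{eq:volume} gives, for each fixed pair $(A_j,A_{j+1})$,
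\[
\pr\Big(X_{A_j}-X_{A_{j+1}}<-\frac{\beta\ell}{4(j+1)^2}\Big)\le\exp\Big(-\frac{\beta\theta_0\,\ell}{8\cdot2^{j}(j+1)^4}\Big).
\]
For large $\beta\theta_0$, half of this exponent outweighs \eqref{eq:entropy}, uniformly in $j$. Only scales with $m_j\ge1$ matter, and for these $2^j\le C\ell^{1/2}$. Since $X_\varnothing=0$, summing over $j$ and $\ell$ gives
\[
\pr\big(X_A<-\beta|D|/2\text{ for some admissible }(D,A)\big)\le\sum_{\ell\ge1}C\log(2\ell)\,e^{-c\beta\theta_0\ell^{1/4}}.
\]
Choose $\theta_0$ to make this at most $\eta/2$. Then choose $\kappa$, and then $\varepsilon$ and $\lambda$.

With probability at least $1-3p$, the cells $\omega_o$, $\omega_{o+e_1}$ and $\omega'_o$ are good. In that case $T(\omega^A)-T(\omega)\ge X_A-2r$ for every $A\subset\Lambda$. For large $\lambda$ we have $3p\le\eta/2$ and $2r\le\beta/2$, which completes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:lro}}\label{ssec:lro}

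We first show that for any $\eta>0$, if $\varepsilon$ is small enough and $\lambda$ is large enough, then
\begin{equation}\label{eq:typical}
\pr(o\text{ is not typical})\le\eta\qquad\text{for all }L\text{ and }o\in\Lambda .
\end{equation}
There are at most $C^\ell$ connected sets of size $\ell$ containing $o$. So for $\beta,\theta>0$, the probability that some connected $D\ni o$ has $\sum_{v\in D}(b_v+b_{v+e_1}+b'_v)>\beta|D|$ is at most
\[
\sum_{\ell\ge1}C^\ell e^{-\theta\beta\ell}\big(\E e^{2\theta b_o}\big)^{3\ell}.
\]
By \eqref{eq:small}, this is as small as we wish if $\theta$, and then $\lambda$, is large. Take $\beta$ and $\varepsilon$ small compared with $c_0$. Outside this event, \eqref{eq:contour} implies $T(\omega^A)\le T(\omega)-c_0|D|/2$, which is unlikely by Proposition~\ref{prop:shift}.

We can thus arrange that each cell lies outside the set of Proposition~\ref{prop:contour} with probability at most $\eta/3$. By Markov's inequality, this set contains more than half of all cells with probability at least $1-2\eta/3$, and then its phase is $s$. This proves \eqref{eq:typical}.

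An ideal cell meets no irregular edge, and the other edges stay within $2\varepsilon$ of its pattern. So $J_v$ equals the state of the dial when $v$ is ideal. By \eqref{eq:typical}, $J_v=\ind{s=-(-1)^{|v|}}$ with probability at least $1-\eta$, and by \eqref{eq:sym}, $s$ is a fair sign. Hence $\operatorname{Cov}(J_u,J_v)$ differs from $(-1)^{|u|+|v|}/4$ by at most $4\eta$. \qed

\subsection{Proof of Theorem~\ref{thm:min}}\label{ssec:min}

Let $q$ be the neighbour of $p_1$ on its wire, and put
\[
\alpha:=\varepsilon-1+\min(\|z-q\|,\|z-p_2\|).
\]
The angles $zp_1q$ and $zp_1p_2$ are obtuse, so $\alpha\in[\varepsilon,2\varepsilon]$. The shortest path from $q$ through $p_1$ and $z$, in either order, has length $2$ if it ends at $p_0$, and length $2+\alpha$ if it ends at $p_2$.

We now index $h$ by the $2n$ slots, and write $T=T(h,\zeta)$. For a slot $i$ in the cell $v$, let
\[
w_i:=2\alpha\ind{v\text{ is not typical}}+C_2(b_v+\varrho_v),\qquad w^2:=\max_i\E w_i^2,
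\]
where $C_2=C_2(d)\ge1$ is a large constant. By \eqref{eq:typical} and \eqref{eq:small}, we can make $w/\alpha$ as small as we wish, uniformly in $L$, by taking first $\varepsilon$ small and then $\lambda$ large.

\paragraph{Changing the slots.}
We claim that for every $h'$,
\begin{equation}\label{eq:slots}
T(h',\zeta)-T(h,\zeta)\le\alpha\big(S_s(h')-S_s(h)\big)+\sum_{i:\,h'_i\ne h_i}w_i,
\end{equation}
where $s$ and $w_i$ refer to the shortest tour of $(h,\zeta)$.

Let $i$ be a changed slot in a typical cell $v$, say the slot in the right half. The dial is in state $t=0$ exactly when $(-1)^{|v|}=s$. The tour runs from the cluster of $q$, through the whole cluster of $p_1$, to the cluster of $p_2$ if $t=0$ and of $p_0$ if $t=1$. This stretch has length at least $2+\alpha h_i\ind{t=0}-6r$. We replace it by a stretch with the same ends that visits the new cluster of $p_1$ and has length at most $2+\alpha h'_i\ind{t=0}+Cb_v$. The stretches of different slots have no edge in common.

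In any other cell, deactivating a slot costs nothing. Activating it costs at most $2\varepsilon+C(b_v+\varrho_v)$, by a detour as in Lemma~\ref{lem:cell}. This proves \eqref{eq:slots}.

\paragraph{Concentration given the counts.}
Let $S:=(S_+,S_-)$. Since $h$ and $\zeta$ are independent, the variance decomposition and Jensen's inequality give
\[
\E\Var(T\mid S)\le\E\Var(T\mid h)+\E\Var(T\mid S,\zeta).
\]
The first term is at most $Cnw^2$, by Lemma~\ref{lem:cell} and the Efron--Stein inequality in the variables $\zeta_v$.

For the second term we use the spectral gap of the Bernoulli--Laplace model \cite{DS}. It states that if $x$ is uniform among the vectors in $\{0,1\}^n$ with a given sum, and $x^{ij}$ is $x$ with coordinates $i$ and $j$ exchanged, then for every function $f$,
\[
\Var f(x)\le\frac1n\sum_{i<j}\E\big(f(x^{ij})-f(x)\big)_+^2 .
\]
Given $S$, the two parity classes of slots are independent vectors of this kind, so the two bounds add. By \eqref{eq:slots}, an exchange within a class increases $T$ by at most $w_i+w_j$. Hence
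\begin{equation}\label{eq:condvar}
\E\Var(T\mid S)\le Cnw^2 .
\end{equation}

\paragraph{Comparison with an independent copy.}
Let $\tilde\omega$ be an independent copy of $\omega$, with tour length $\tilde T$ and counts $\tilde S$. Obtain $h'$ from $h$ by changing, in each class, a uniformly chosen smallest set of slots such that $S(h')=\tilde S$. Given $\tilde S$, the configurations $(h',\zeta)$ and $\tilde\omega$ are independent and have the same law. So \eqref{eq:condvar} gives $\E|\tilde T-T(h',\zeta)|\le C\sqrt n\,w$.

Given both configurations and all tie-breaking choices, a slot is changed with probability at most
\[
\sum_{\pm}\Big(\frac{4|\tilde S_\pm-S_\pm|}{n}+\ind{|S_\pm-n/2|>n/4}\Big).
\]
This variable has $L^2$-norm at most $C/\sqrt n$. By the Cauchy--Schwarz inequality, the last sum in \eqref{eq:slots} has mean at most $C\sqrt n\,w$. Altogether,
\begin{equation}\label{eq:compare}
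\tilde T\le(T-\alpha S_s)+\alpha\tilde S_s+\mathcal R,\qquad \mathcal R\ge0,\quad\E\mathcal R\le C\sqrt n\,w .
\end{equation}

\paragraph{Conclusion.}
Put $g:=\E[T-\alpha S_s]$. By \eqref{eq:sym}, each value of $s$ has probability $1/2$, and the conditional mean of $T-\alpha S_s$ given either value is $g$. Condition \eqref{eq:compare} on $\tilde\omega$ and on each value of $s$ in turn. This gives
\[
\tilde T\le g+\alpha\min(\tilde S_+,\tilde S_-)+2\E[\mathcal R\mid\tilde\omega].
\]
Thus $M:=T-\alpha\min(S_+,S_-)$ satisfies $\E(M-g)_+\le C\sqrt n\,w$. Also $\E M\ge g$, since $S_s\ge\min(S_+,S_-)$. Therefore
\[
\E|M-\E M|=2\E(M-\E M)_+\le C\sqrt n\,w .
\]
By the classical central limit theorem, the centred version of $2\min(S_+,S_-)/\sqrt n$ converges in distribution to $Y_\star$. It is bounded in $L^2$, so it also converges in $d_W$. The limit superior in the theorem is thus at most $Cw/\alpha$, with $w$ replaced by its supremum over $L$. This can be made smaller than $\delta$. \qed

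\subsection{Proofs of Theorem~\ref{thm:noclt} and Corollary~\ref{cor:iid}}\label{ssec:noclt}

\begin{proof}[Proof of Theorem~\ref{thm:noclt}]
The Efron--Stein inequality, Lemma~\ref{lem:cell} and \eqref{eq:small} give $\Var T_L\le Cn$. Apply Theorem~\ref{thm:min} with $\delta=\delta_\star/2$, and let $Y_L:=2(T_L-\E T_L)/(\alpha\sqrt n)$. Then $\liminf_L\E|Y_L|\ge\delta_\star/2$, which gives the lower bound on the variance.

Suppose that $(T_L-a_L)/c_L$ converges to a standard normal variable along a subsequence. As $(Y_L)$ is tight, we may assume that $Y_L$ converges in distribution along it, to $Y$ say. By the convergence of types theorem, $Y$ is normal or constant. It is centred, because $(Y_L)$ is bounded in $L^2$. But $d_W(Y,Y_\star)\le\delta_\star/2$, which contradicts the definition of $\delta_\star$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iid}]
Let $m:=\lfloor\int_{W_L}\rho\rfloor\le C\lambda n$, and let $x_1,x_2,\dots$ be i.i.d.\ with the given density. Realize the Poisson process as the first $m'$ of these points, where $m'$ is an independent Poisson variable. Let $T'_L$ be the length of the shortest tour through the first $m$ points.

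The event $m'<m/2$ has probability at most $e^{-cm}$, and contributes $o(1)$ to $\E|T_L-T'_L|$. Otherwise, the two samples differ by $|m'-m|$ points. Each of these changes the length by at most twice its distance to $\mathcal X:=\{x_i:i\le m/2\}$.

For large $\lambda$, the mean of this distance is at most $C/\lambda$. Indeed, given the new point, the distance has bounded second moment. With probability at least $1-C/\lambda$, the point is within $r$ of a vertex of $G_L$. In that case $\mathcal X$ has a point within $2r$ of it, except with probability at most $e^{-\lambda/3}$.

Since $\E|m'-m|\le C\sqrt{\lambda n}$, we obtain $\E|T_L-T'_L|\le C\sqrt{n/\lambda}+o(1)$. For large $\lambda$ this is an arbitrarily small multiple of $\alpha\sqrt n$, so Theorem~\ref{thm:min} carries over to $T'_L$.

Apply it with $\delta=\delta_\star/4$. As in the previous proof, a normal subsequential limit would produce a normal or constant variable $Y$ with $d_W(Y,Y_\star)\le\delta_\star/4$, by lower semicontinuity of $d_W$. Then $|\E Y|\le\delta_\star/4$, so that $d_W(Y-\E Y,Y_\star)\le\delta_\star/2$. This is again a contradiction.
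\end{proof}

\end{document}
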